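\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\al{\alpha}\def\de{\delta}\def\ga{\gamma}\def\ka{\kappa}
\def\lm{\lambda}\def\te{\theta}\def\ve{\varepsilon}\def\vp{\varphi}
\def\si{\sigma}\def\ZZ{\mathbb Z}\def\la{\langle}\def\ra{\rangle}
\title{The Optimal Uniform Flux for Free Fermions\\ on the Square Lattice at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

A particle hopping on $\ZZ^2$ in a uniform magnetic field, with flux $2\pi\al$ per plaquette, is described by the Harper operator $H_\al$, the sum of the four unit magnetic translations. Let $E_\al(u)$ $(0<u<1)$ be the nonincreasing quantile function of its density of states, and set
$$K(\nu,\al):=\int_0^\nu E_\al(u)\,du .$$
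The density of states is even, so $-K(\nu,\al)$ is the ground state energy per site of spinless free fermions of density $\nu$. In 1989 Hasegawa, Lederer, Rice and Wiegmann \cite{HLRW} conjectured on numerical evidence that this energy is lowest when there is one flux quantum per particle, that is, when $\al=\nu$.

Rammal and Bellissard \cite{RB} supported the conjecture by semiclassical expansions. Lieb \cite{L} proved it for $\nu=1/2$ by reflection positivity. Recently Zhang \cite{Z} treated $\nu=1/3,1/4,1/5$, using computer-assisted sums of squares. These theorems also allow non-uniform competitors, but they concern four rational densities. Here we prove the conjecture in its original form, for uniform fields, at every real density $0<\nu<1$ (Theorem \ref{main}):
$$K(\nu,\al)<K(\nu,\nu)\qquad\text{unless }\al\equiv\pm\nu\pmod 1 .$$

Two regimes are delicate. At small density the fluxes $\nu,\nu/2,\nu/3,\dots$ have the same energy up to order $\nu^2$. To separate them we dominate $H_\al$ by a difference operator built from $U_q(\mathfrak{sl}_2)$, and specialize its parameters so that a primitive vector appears. The submodule generated by this vector gives a positive Slater determinant, and hence a bound for sums of eigenvalues (Proposition \ref{prim}). Such specializations are known from \cite{WZ} and, for cyclic representations of higher rank, from \cite{N}.

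When $\al$ is close to $\nu$, we have to show that the slope of $K(\al,\al)$ lies in the spectral gap at filling $\al$. This gap closes at $\al=0$ and at $\al=1/2$. We bound its edges by Gaussian projections \cite{Bo} and by positivity of moments in eigenstates, as in the bootstrap method \cite{HHK}. We bound the slope by sum rules in the spirit of \cite{HS}.

In section 2 we review the rotation algebra, and in section 3 two of its representations. Section 4 contains the specialization and treats weak fields. Sections 5 and 6 estimate the gap and the slope for strong fields. In section 7 the estimates are put together. Every numerical step reduces to evaluating or differentiating explicit elementary functions of one variable. Decimal bounds are rounded in the safe direction.

\section{Rotation algebras}

\subsection{Definitions}
Let $\mathcal A_\al$ be the $C^*$-algebra generated by unitaries $W_n$ $(n\in\ZZ^2)$ with $W_nW_m=e^{i\pi\al\, n\wedge m}W_{n+m}$, and let $\tau(W_n)=\de_{n,0}$. Let $e_j$ $(j\in\ZZ/4)$ be the unit vectors in counterclockwise order. Put $T_j:=W_{e_j}$ and $H=H_\al:=\sum_jT_j$. The density of states is the distribution of $H$ under $\tau$. It is even in $\al$, of period $1$, and weakly continuous in $\al$. The automorphism $W_n\mapsto(-1)^{n_1+n_2}W_n$ sends $H$ to $-H$, so $K(1-\nu,\al)=K(\nu,\al)$. Thus we assume $0\le\al\le1/2$ and $0<\nu\le1/2$. We use the notations
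$$\te=\pi\al,\quad \ga=\te/2,\quad \de=\tfrac12-\al,\quad F(\al)=K(\al,\al),$$
$$c=\cos\te,\quad s=\sin\te,\quad C=\cos2\te,\quad S=\sin2\te .$$
We have $K(\nu,\al)\le\mu\nu+\tau(H-\mu)_+$ for every $\mu$. Counting closed walks gives
\begin{equation}\label{mom}
\tau(H^2)=4,\qquad \tau(H^4)=28+8C,\qquad \tau(H^6)=208+144C+48C^2 .
\end{equation}
Hence, by H\"older's inequality,
\begin{equation}\label{hol}
K(\nu,\al)^2\le\nu\Big(2-\int_\nu^{1/2}E_\al^2\Big),\qquad K(\nu,\al)^6\le\nu^5(104+72C+24C^2).
\end{equation}
We call $a>b$ \emph{gap bounds} at $\al$ if $E_\al\ge a$ on $(0,\al)$ and $E_\al\le b$ on $(\al,1)$. In that case
\begin{equation}\label{lin}
K(\nu,\al)\le\begin{cases}F(\al)-a(\al-\nu)&(\nu<\al),\\ F(\al)+b(\nu-\al)&(\nu>\al).\end{cases}
\end{equation}

\subsection{Relations}
Put $Y_j:=W_{e_j+e_{j+1}}$ and
\begin{gather*}
D=\sum i^jT_j,\quad N=\sum(-1)^jT_j,\quad \Omega=(1+i)\sum i^jY_j,\\
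w=\sum Y_j,\quad z=\sum T_j^2,\quad v=\sum Y_j^2,\\
D'=\sum i^j(W_{2e_j+e_{j+1}}+W_{e_j+2e_{j+1}}),\quad
G=\sum(W_{2e_j+e_{j+1}}-W_{2e_j-e_{j+1}}).
\end{gather*}
Multiplying out, we get the following relations, in which braces denote anticommutators:
\begin{gather}
H^2=4+z+2cw,\qquad N^2=H^2-4cw,\label{r1}\\
D^*D=8-H^2+2(c+s)w,\qquad DD^*=8-H^2+2(c-s)w,\label{r2}\\
[D,H]=2s\Omega,\qquad c\,\mathrm{Re}(D^*\Omega)=4c^2H+\tfrac12(s-c)\{H,w\},\label{r3}\\
\mathrm{Re}\{D^*,\Omega\}=8cH-\{H,w\},\qquad [D,H^2]=2S(2D+(1+i)D'),\label{r4}\\
\Omega^*\Omega=2(4-v+2Sz),\qquad \Big(\sum(-1)^jY_j\Big)^2=4+v-2Cz,\label{r5}\\
\tfrac12\{H^2,w\}-8c^2w=2c\big(4+(4c^2-1)v\big)+\tfrac{C}{2is}[H,G].\label{r6}
\end{gather}
Eliminate $w$ between $DD^*\ge0$ and $N^2\ge0$ if $\al\le1/4$, and between $DD^*\ge0$ and $D^*D\ge0$ otherwise. This gives
\begin{equation}\label{norm}
\|H\|^2\le16/(1+\min(1,\tan\te)).
\end{equation}

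\subsection{Differentiation in the flux}
Define a positive measure $\Gamma$ on $(\mathrm{spec}\,H)^2$ by
$$\iint f(x)g(y)\,d\Gamma=\tau(f(H)D^*g(H)D).$$
It is invariant under $(x,y)\mapsto(-x,-y)$. Let $\Gamma^t$ be its transpose. The derivations $\partial_jW_n=in_jW_n$ satisfy $(\partial_1+i\partial_2)H=iD$ and $(\partial_1^2+\partial_2^2)H=-H$. Integration by parts gives, for $g$ smooth near the spectrum,
\begin{equation}\label{fsum}
\iint\frac{g(x)-g(y)}{x-y}\,d\Gamma=\tau(g(H)H).
\end{equation}

We use the following known facts \cite{Be,ST}. If $\mu\notin\mathrm{spec}\,H_\al$, the same holds for nearby $\al$. The Fourier coefficients of $P=1(H>\mu)$ are then $C^1$ in $\al$, and they and their derivatives decrease rapidly. Moreover $d\tau(P)/d\al$ is an integer, the Chern number.

Suppose that $a>b$ are gap bounds. On $\{x\ge a,\ y\le b\}$ set
$$\chi_+=\frac{\pi\Gamma}{(x-y)^2},\qquad\chi_-=\frac{\pi\Gamma^t}{(x-y)^2},\qquad \chi=\chi_+-\chi_-,\qquad\bar\chi=\chi_++\chi_- .$$

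\begin{lem}\label{der}
On an open interval where gap bounds exist, $F$ is $C^1$ and
\begin{equation}\label{chi}
\int d\chi=1,\qquad F'=\int\frac{x+y}2\,d\chi,\qquad\int(x-y)\,d\bar\chi=\pi F .
\end{equation}
In particular,
\begin{equation}\label{lip}
a-\tfrac\pi2F\le F'\le b+\tfrac\pi2F .
\end{equation}
\end{lem}

\begin{proof}
Let $P=1(H\ge a)$, and let a dot denote differentiation of Fourier coefficients in $\al$. From $P^2=P$ we get $\dot P=\dot PP+P\dot P-i\pi[\partial_1P,\partial_2P]$. This determines the diagonal blocks of $\dot P$. Together with $[H,\partial_jP]=[P,\partial_jH]$ it gives $\tau(f(H)\dot P)=\frac12\int(f(x)+f(y))\,d\chi$. Taking $f=1$ and $f(x)=x$, we obtain the first two formulas, which are the usual St\v reda and magnetization formulas. The third is (\ref{fsum}) for $g(H)=P$.

It follows that $F'+\frac\pi2F=\int x\,d\chi_+-\int y\,d\chi_-\ge a$. The upper bound is similar.
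\end{proof}

\section{Representations}

\subsection{The chiral representation}
Let $W_n$ act by $(W_n\psi)(x)=e^{i(n_2-n_1)(x+(n_1+n_2)\ga)}\psi(x+(n_1+n_2)\te)$ on each progression $x_0+\te\ZZ$ (see \cite{WZ,BJK}). Then $\tau$ is the mean diagonal entry, and
$$(H\psi)(x)=2\cos(x+\ga)\psi(x+\te)+2\cos(x-\ga)\psi(x-\te).$$
An \emph{arch} is a Jacobi matrix with zero diagonal which has the following two properties. Its sites are consecutive points, at distance $\te$, of $[-\frac\pi2-\ga,\frac\pi2+\ga]$. Its entry $J_\xi\ge0$ on the bond with midpoint $\xi$ satisfies
\begin{equation}\label{arch}
J_\xi^2\le4\cos\xi\,\max(\cos\xi,2\sin\ga).
\end{equation}
For $k\le1+1/(2\al)$, let $S_k$ be an upper bound for the sum of the $k$ largest eigenvalues of every arch with at least $2k$ sites.

\begin{lem}\label{split}
Let $0<\al\le0.24$.

(i) If $\Phi\ge0$ is concave and nondecreasing on $[0,\infty)$ and $\Phi(k\al)\ge\al S_k$ for all $k$, then $K(\nu,\al)\le\Phi(\nu)$.

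(ii) If $E_\al\ge a>S_2/2$ on $(0,\al)$, then $E_\al\le S_2-a$ on $(\al,1)$.
\end{lem}

\begin{proof}
Make the entries of $H$ nonnegative by a change of gauge. For each zero of the cosine take a nearest site. Its two bonds $J,J'$ satisfy $J+J'\le4\sin\ga$. Replace the site by two copies, one on each side, with bonds $\sqrt{J(J+J')}$ and $\sqrt{J'(J+J')}$. We obtain a direct sum of arches, with $\al$ arches per original site. The operator $H$ is its compression under the isometry which gives the two copies the weights $\sqrt{J/(J+J')}$ and $\sqrt{J'/(J+J')}$.

At most half of the eigenvalues of an arch are positive. By interlacing, $\tau(H-\mu)_+\le\al\max_k(S_k-\mu k)_+$ for $\mu\ge0$. Taking for $\mu$ a slope of $\Phi$ at $\nu$ gives (i).

In (ii), every arch has at most one eigenvalue $\ge a$, and such eigenvalues have density at least $\al$. So almost every arch has one, and its second eigenvalue is at most $S_2-a$.
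\end{proof}

\subsection{The Schr\"odinger representation}
Put
$$\Lambda(\nu):=4\nu\exp\Big(-\frac{\pi\nu}2-\frac{\pi^2\nu^2}{800}\Big),$$
which is increasing and concave on $[0,1/2]$. For $m\in\ZZ^2$ put
\begin{align*}
h_m&=\tfrac12\big((-1)^{m_2}\cosh\pi m_1+(-1)^{m_1}\cosh\pi m_2\big),\\
M_m&=4-4e^{-2\pi\de}(-1)^{m_1+m_2}\cosh\pi m_1\cosh\pi m_2-8c\,e^{-\pi\de}h_m .
\end{align*}

\begin{pro}\label{gauss}
(i) $F(\al)>\Lambda(\al)$ for $0<\al\le0.3$.

(ii) For $0<\al\le1/3$ we have $E_\al\ge a_G(\al):=4e^{-\ga}(1-18.3\,e^{-\pi/(2\al)})$ on $(0,\al)$.

(iii) Let $0<\de\le0.26$ and $\ve=e^{-\pi/(4\de)}$. If $0\le b\le\sqrt2$ and
\begin{equation}\label{cen}
M_0-b^2+4\ve|M_{(1,0)}-b^2|+4\ve^2|M_{(1,1)}-b^2|+4500\,\ve^4\le0,
\end{equation}
then $|E_\al|\le b$ on $(\al,1-\al)$. For $\de\le0.11$ we may take $b=10\de^{3/2}$.
\end{pro}

\begin{proof}
Represent $\mathcal A_\al$ on $L^2(\mathbb R)$ by phase space translations along a square lattice. Let $g$ be the normalized Gaussian, and $g_m$ its translates along the commuting lattice. With $\ve=e^{-\pi/(2\al)}$,
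$$\la g,W_ng_m\ra=(-1)^{n\wedge m}e^{-\ga|n|^2}e^{-\pi n\cdot m}\ve^{|m|^2}.$$
By Poisson summation, $Z:=\sum_m|g_m\ra\la g_m|=\al\sum_ne^{-\ga|n|^2}W_n$ (see \cite{Bo}). Thus $\tau(ZX)=\al\la g,Xg\ra$. For fluxes up to $0.52$ we have $\sum_{m\ne0}\ve^{|m|^2}<1$. So the $g_m$ form a Riesz sequence, $0\le Z\le2$, and the support projection of $Z$ has trace $\al$.

(i) The operator $2Z-Z^2$ lies between $0$ and this projection. Therefore
$$F(\al)\ge\tau((2Z-Z^2)H)=4\al e^{-\ga}\Big(1-\sum_{m\ne0}h_m\ve^{2|m|^2}\Big)\ge4\al e^{-\ga}(1-22\ve^2).$$
For $\al\le0.3$ we have $22\ve^2<1-e^{-\ga^2/200}$.

(ii) If $1-\lm\ge\sum_{m\ne0}|h_m-\lm|\ve^{|m|^2}$, the matrix of $H-4e^{-\ga}\lm$ between the $g_m$ is diagonally dominant, hence nonnegative. This holds for $\lm=1-18.3\ve$ and $\al\le1/3$. Now use the min-max principle.

(iii) The elements $W'_n=(-1)^{n_1+n_2+n_1n_2}W_{(n_1-n_2,\,n_1+n_2)}$ satisfy the relations of $\mathcal A_{-2\de}$. By (\ref{r1}),
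$$H^2=4-\sum_{|n|^2=2}W'_n-2c\sum_{|n|=1}W'_n .$$
For the Gaussians of this algebra we get $\la g,H^2g_m\ra=M_m\ve^{|m|^2}$. The terms $|M_m-b^2|\ve^{|m|^2}$ with $|m|\ge2$ add up to less than $4500\ve^4$. So (\ref{cen}) makes $b^2-H^2$ nonnegative on a projection of trace $2\de$. For the last assertion substitute $b^2=100\de^3$, using $M_0=8e^{-\pi\de}(\sinh\pi\de-\sin\pi\de)$.
\end{proof}

\section{Primitive vectors}

\subsection{Specialization of parameters}
Let $1\le\ka\le2$, $0<\rho\le1$ and $0<\eta\le\pi/2$. Set
$$A=\frac2{1+\rho\sin\eta},\qquad B(\xi)=A(1-\rho\sin(\ka\xi-\eta))\ge0,$$
$$(\mathcal L\psi)(x)=B(\ga+x)\psi(x+\te)+B(\ga-x)\psi(x-\te).$$
On the functions $u_j=e^{i\ka jx}$ we have
\begin{equation}\label{act}
\begin{split}
A^{-1}\mathcal Lu_j=2\cos(\ka\te j)\,u_j&-\rho\sin(\ka\te(j+\tfrac12)-\eta)\,u_{j+1}\\
&+\rho\sin(\ka\te(j-\tfrac12)+\eta)\,u_{j-1}.
\end{split}
\end{equation}
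Up to constants, the last two terms are the raising and lowering operators of $U_q(\mathfrak{sl}_2)$ with $q=e^{i\ka\te}$. We specialize
\begin{equation}\label{spec}
\eta=k\ka\ga\qquad(k\in\ZZ_{>0}).
\end{equation}
Then $u_{(k-1)/2}$ is primitive. The $k$ vectors $u_{(k-1)/2},u_{(k-3)/2},\dots,u_{(1-k)/2}$ span a submodule.

\begin{pro}\label{prim}
Assume (\ref{spec}) and $\ka(\pi+2\te)<2\pi$. Suppose that $B(\xi)B(-\xi)$ dominates the right side of (\ref{arch}) for $|\xi|\le\pi/2$. Then we may take
$$S_k=\frac{4\sin\eta}{(1+\rho\sin\eta)\sin\ka\ga}.$$
\end{pro}

\begin{proof}
By (\ref{act}), this number is the trace of $\mathcal L$ on the submodule. The top exterior power of the submodule is spanned by $\Psi=\prod_{i<j}\sin\frac\ka2(x_j-x_i)$. Hence $\sum_i\mathcal L_{x_i}\Psi=S_k\Psi$.

The function $\Psi$ is positive on increasing $k$-tuples of sites of an arch. It stays nonnegative when one point makes a step out of the arch. So $\Psi$ is a positive supersolution for the $k$-fermion operator of $\mathcal L$ truncated to the arch. That operator has nonnegative entries, so its spectral radius is at most $S_k$.

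The truncation has the same eigenvalues as the Jacobi matrix with entries $\sqrt{B(\xi)B(-\xi)}$. By the Perron--Frobenius theorem, the top $k$-fermion eigenvalue increases with the entries.
\end{proof}

\begin{lem}\label{dom}
Put
$$p_1=\frac{\rho\ka}{\sin\frac\pi{2\ka}},\qquad p_0=\sin\eta-\rho\ka\cot\frac\pi{2\ka},\qquad r=(1-\rho^2)\cos^2\eta .$$
The domination in Proposition \ref{prim} holds if $p_0\ge0$ and
\begin{gather}
\ka^2\rho(\rho+\sin\eta)\le(1+\rho\sin\eta)^2,\label{T}\\
p_1\big(p_0+\sqrt{p_0^2+r}\,\big)\ge(1+\rho\sin\eta)^2\sin\ga .\label{J}
\end{gather}
\end{lem}

\begin{proof}
We have $B(\xi)B(-\xi)=A^2((\rho\cos\ka\xi+\sin\eta)^2+r)$. Expanding in $1-\cos\ka\xi$ shows that this is at least $4(1-p)^2$, where
$$p=\frac{\rho(\rho+\sin\eta)}{(1+\rho\sin\eta)^2}(1-\cos\ka\xi)\le\frac{1-\cos\ka\xi}{\ka^2}\le1-\cos\xi .$$
So it is at least $4\cos^2\xi$.

Next, $\cos\ka\xi$ is a convex function of $u=\cos\xi\in[0,1]$. Its tangent at $\xi=\pi/(2\ka)$ gives $\rho\cos\ka\xi+\sin\eta\ge p_1u+p_0$. Since $(p_1u+p_0)^2+r\ge2p_1u(p_0+\sqrt{p_0^2+r})$, condition (\ref{J}) gives the lower bound $8u\sin\ga$.
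\end{proof}

\subsection{Weak fields}

\begin{pro}\label{weak}
(i) If $0\le\al\le0.15$ and $1.25\al\le\nu\le0.3$, then $K(\nu,\al)\le\Lambda(\nu)$.

(ii) For $0<\al\le0.24$, gap bounds are given by $a_G(\al)$ and
$$b=\begin{cases}4-9.1\ga&(\al\le0.15),\\[2pt]
\dfrac{8\cos(1.19\ga)}{1+\sin(1.19\te)}-a_G(\al)&(\al\ge0.15).\end{cases}$$
\end{pro}

\begin{proof}
Let $0<\al\le0.15$. For $k=1$ take $\ka=\rho=1$. Lemma \ref{dom} applies and gives $S_1=4/(1+\sin\ga)$.

For $k\ge2$ and $g:=k\ga\le0.15\pi$, take $\ka=1+0.6g$ and $\rho=1-g/8$. Then $\rho\sin\eta\ge g+0.475g^2-0.41g^3$. So the right side of (\ref{T}) exceeds the left by at least
$$0.05g+0.199g^2-0.319g^3-0.279g^4-0.242g^5>0 .$$
Also $p_0>0$. It suffices to check (\ref{J}) with $g/2$ in place of $\ga$. The ratio of its two sides then decreases in $g$, and it exceeds $1.029$ at $g=0.15\pi$. Since $k\sin(\eta/k)\ge2\sin(\eta/2)$, we obtain
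\begin{equation}\label{Sk}
\al S_k\le4k\al\,\frac{\cos(\eta/2)}{1+\rho\sin\eta}\le\Lambda(k\al).
\end{equation}
Indeed, $g^{-2}$ times the logarithm of the ratio of the last two expressions decreases from $0.095$ at $g=0$ to a value above $0.011$ at $g=0.15\pi$.

For $k\al>0.3$ keep the values of $\ka$ and $\rho$ belonging to $g=0.15\pi$. The product $B(\xi)B(-\xi)$ increases with $\eta$ as long as $\rho^2(1+\cos\ka\xi)\ge1-\rho\sin\eta$. Here the left side exceeds $0.5$ and the right side is below $0.47$, so the domination persists. We get
$$\al S_k\le\frac{2.0158\sin\eta}{1+\rho\sin\eta},\qquad\eta=\tfrac\pi2\ka\,k\al<\tfrac\pi2 .$$
This concave function of $k\al$ lies below the tangent of $\Lambda$ at $0.3$. The least distance occurs near $k\al=0.32$ and exceeds $0.0006$.

Let $\Phi$ be the polygon through $(0,0)$, $(\al,\al S_1)$ and $(2\al,\Lambda(2\al))$, continued by $\Lambda$ up to $0.3$ and then by that tangent. It is concave. At $2\al$ this amounts to $(1+2\ga+\ga^2/25)(1+\sin\ga)\ge e^{2\ga+\ga^2/50}$. Lemma \ref{split} gives $K\le\Phi$. For $\ga\le0.075\pi$ we have
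$$\frac3{1+\sin\ga}+2e^{-2\ga}\le5e^{-5\ga/4-\ga^2/128},$$
so $\Phi(1.25\al)\le\Lambda(1.25\al)$. Now (i) follows from the concavity of $\Lambda$, and for $\al=0$ by continuity.

By (\ref{Sk}), $S_2-a_G\le8e^{-2\ga}-4e^{-\ga}+74e^{-\pi/(2\al)}$. This is convex in $\ga$ and at most $4-9.1\ga$ at both ends. So (ii) holds for $\al\le0.15$.

For $0.15\le\al\le0.24$ take $k=2$, $\ka=1.19$ and $\rho=1$. Then (\ref{T}) is clear. As functions of $\sin\eta$, the left side of (\ref{J}) is affine and the right side is convex. At the two ends (\ref{J}) reads $0.557>0.548$ and $1.171>1.169$.
\end{proof}

\section{The gap for strong fields}

An \emph{eigenstate} at $E\in\mathrm{spec}\,H$ is a state $\la\cdot\ra$ of $\mathcal A_\al$ with $\la(H-E)^2\ra=0$. One exists for every such $E$, and $\tau$ disintegrates over the density of states into eigenstates. Put $t=\cot\te=\tan\pi\de$ and
$$R(t)=\frac{16t(1+t)^2(1+3t^2-2t^3)}{(1+t^2)(1+7t+9t^2-t^3)},\qquad
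Q(t)=\frac{(1+t^2)^2}{8(1+7t+9t^2-t^3)} .$$
On $[0,1/\sqrt3]$, $R$ increases and $Q$ decreases. Let $P_0=1(H^2<8c^2)$, $P_1=1-P_0$ and $w_0=\tau(P_1w)=-\tau(P_0w)$.

\begin{pro}\label{gap}
Let $1/4<\al<1/2$.

(i) We have $8c^2\notin\mathrm{spec}\,H^2$ and $\tau(P_0)=2\de$. In an eigenstate, $\la w\ra$ has the sign of $E^2-8c^2$. Moreover $c\le w_0\le8\de/(c+s)$.

(ii) Let $\al>1/3$, $X\in\mathrm{spec}\,H^2$ and $X>8c^2$. Then
$$X\ge R(t)+Q(t)X^2\quad\text{or}\quad
X\ge\min\Big(4+8c^2-\frac4{3-4c^2},\ \frac{16t(1+t)}{1+4t}\Big).$$

(iii) For $\de\le0.11$ we have $E_\al^2\ge16\pi\de/(1+10.5\de)$ on $(0,\al)$.
\end{pro}

\begin{proof}
Take an eigenstate and write $X=E^2$. By (\ref{r6}),
\begin{equation}\label{E}
(X-8c^2)\la w\ra=2c\big(4+(4c^2-1)\la v\ra\big)>0,
\end{equation}
because $\|v\|\le4$ and $|4c^2-1|<1$. So $\sqrt8\,c$ lies in a gap, and by 2.3 the trace $\tau(P_0)$ is affine in $\al$. For $\al$ slightly less than $1/3$ it equals $2\de$, by Proposition \ref{gauss}. Next, $8c=\tau(H^2w)\le8\tau(P_1w)$ by (\ref{r1}) and (\ref{norm}). The upper bound for $w_0$ follows from $D^*D\ge0$.

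For (ii) put $\zeta=\la w\ra/c>0$ and $u=4-\la v\ra$. Then $\la z\ra=X-4-2c^2\zeta$, and (\ref{E}) and (\ref{r5}) give
\begin{equation}\label{u}
2(1-4c^2)u=(X-8c^2)\zeta-32c^2,\qquad u\le8-2C\la z\ra .
\end{equation}
Let $V=ED-2(c+s)\Omega$. By (\ref{r2}), (\ref{r3}) and (\ref{r5}), $\la V^*V\ra$ equals
$$\Pi:=X\big(8-X-16c(c+s)+(2c(c+s)+4C)\zeta\big)+8(c+s)^2(u+2S\la z\ra).$$
Thus $\Pi\ge0$. Replace $u$ by its upper bound in (\ref{u}). The resulting expression decreases in $\zeta$, and at $\zeta=4$ it is a positive multiple of $X-R-QX^2$. This settles the case $\zeta\ge4$.

If $\zeta<4$, use the equality in (\ref{u}) to regard $\Pi$ as an affine function of $\zeta$. Suppose that $X$ is less than the minimum in (ii). At $\zeta=0$ we have $u\le-16c^2$, so
$$\Pi(0)<8X-8(c+s)^2(16c^2+2S(4-X))\le8X-32t(4+4t-X)<0 .$$
Hence $\Pi(4)\ge0$. The condition $X\le4+8c^2-4/(3-4c^2)$ says exactly that the inequality in (\ref{u}) holds at $\zeta=4$. So again $X\ge R+QX^2$.

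For (iii) let $X_1=16t/(1+10t/3)$, which is less than the minimum in (ii). The number $R+QX_1^2-X_1$ is a positive multiple of
$$3-44t+176t^2+370t^3+115t^4-190t^5-182t^6>0 .$$
So $X_1$ lies below the smaller root of $X=R+QX^2$. Finally $t\ge\pi\de$.
\end{proof}

By Propositions \ref{gauss}, \ref{weak} and \ref{gap}, gap bounds exist at every $\al\in(0,1/2)$. We now apply the weak field estimate to flux $4\de$. Put
$$\vp(u):=\min(21.3u,\ 17.3u+0.04),\qquad \bar E(u):=E_\al(\tfrac12-u).$$

\begin{lem}\label{maj}
For $0\le\de<\si\le0.11$ we have $\int_\de^\si\bar E^2>\int_\de^\si\vp$. Consequently
$$\int_\de^\si\bar E>\int_\de^\si\sqrt\vp,\qquad\text{and}\qquad
\tau(P_1|H|^{-5})\le0.000637\,\de^{-3/2}+1\quad(0<\de\le0.01).$$
\end{lem}

\begin{proof}
The mean of $\vp$ on $[\de,\si]$ is at most $\vp((\de+\si)/2)$. Let first $\si<3\de$. The concave function in Proposition \ref{gap}(iii) exceeds $42.6\de$ on $(0,0.01]$, $34.6\de+0.04$ on $[0.01,0.11/3]$, and $8.65\de+0.9915$ on $[0.11/3,0.11]$. This gives the claim.

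Let $\si\ge3\de$. Choose $0\le P\le1$, a function of $H^2$, which fills the lowest part of its spectrum up to trace $2\si$. The element $-z$ has the distribution of $H_{4\de}$. By Proposition \ref{weak}(i), $\tau(Pz)\ge-8\si e^{-\pi\si}$. If $\de>0$, then also $\tau(Pw)\ge-w_0$ and $\int_0^\de\bar E^2\le100\de^4$. Thus (\ref{r1}) yields
\begin{align*}
\int_\de^\si\bar E^2&\ge4\si(1-e^{-\pi\si})-\frac{8\de t}{1+t}-100\de^4\\
&\ge4\si(1-e^{-\pi\si})-8\pi\de^2+58\de^3 .
\end{align*}
The last expression minus $\int_\de^\si\vp$ decreases in $\de$, so we may take $\de=\si/3$. It then suffices that
$$9.773\si-17.6\si^2+18.8\si^3>\min(9.467\si,\ 7.689\si+0.0267).$$
The left side is concave. It exceeds the first function on $(0,0.016]$ and the second on $[0.016,0.11]$.

For $f$ concave and increasing, $f(\bar E^2)-f(\vp)\ge f'(\bar E^2)(\bar E^2-\vp)$, and $f'(\bar E^2)$ is positive and nonincreasing. Integration by parts gives $\int_\de^\si f(\bar E^2)>\int_\de^\si f(\vp)$. Take $f(X)=\sqrt X$ and $f(X)=-X^{-5/2}$. For $\de\le0.01$ we have $2\int_\de^{0.11}\vp^{-5/2}\le0.000637\de^{-3/2}+0.15$. Beyond $0.11$ we have $\bar E^2>0.98$, so the rest contributes less than $0.83$.
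\end{proof}

\section{The slope for strong fields}

In this section $0.29\le\al<1/2$, and $a>b$ are gap bounds. The spectrum lies in $[-b,b]\cup\pm[a,\sqrt8]$. Put $\Delta=[a,\sqrt8]\times[-b,b]$. The reflection $(x,y)\mapsto(-y,-x)$ exchanges $\chi_+$ and $\chi_-$ on $\{y\le-a\}$. Hence $\chi(\Delta)=1$.

\subsection{Sum rules}
For $g$ smooth near the spectrum, let
$$\Psi_g(x,y)=g(x)-g(y)-\tfrac12(g'(x)+g'(y))(x-y).$$

\begin{lem}
We have
\begin{gather}
\iint\Psi_g\,d\Gamma=2s\,\tau\big((2g(H)+Hg'(H))w\big)-8sc\,\tau(Hg'(H)),\label{trap}\\
\int_\Delta xy(x-y)^2\,d\chi\ge0,\qquad
\int_\Delta(x^2-y^2)\,d\bar\chi\le16\pi\de-2\pi c^2 .\label{sums}
\end{gather}
\end{lem}

\begin{proof}
By (\ref{r2}), $\iint(g(x)-g(y))d\Gamma=4s\,\tau(g(H)w)$. By (\ref{r3}) and (\ref{r4}),
$$\iint(g(x)+g(y))(x-y)\,d\Gamma=4s\,\tau(g(H)H(4c-w)).$$
These give (\ref{trap}).

Take $g(H)=H^2P_0$. Then the right side of (\ref{trap}) is nonpositive. The kernel $\Psi_g$ equals $-xy$ on $\Delta$, and it vanishes unless exactly one of $x,y$ lies in $[-b,b]$. This is the first inequality.

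For the second, subtract (\ref{fsum}) with $g(H)=2HP_0$ from $\tau(P_0\{D^*,D\})$. The integral is found to be $2\pi(8\de-\tau(P_0H^2)-cw_0)$.
\end{proof}

\begin{pro}\label{low}
Let $\beta>0$, $b\le a/2$ and $\frac{\sqrt8-a}{2(\sqrt8+a)}\le\lm\le\frac12-\beta a^3$. Put
$$\mu=(\tfrac12+\lm)a-\frac{(\frac12-\lm-\beta a^3)^2}{8\beta a^2},\qquad U=\frac{x+y}2-\beta xy(x-y)^2 .$$
Suppose that $24\beta b\le\frac12+\lm$, and that $U-\lm(x-y)\le\mu$ on the sides $y=\pm b$ of $\Delta$. Then $F'\ge\mu-\lm\pi F$.
\end{pro}

\begin{proof}
On $\Delta$ the function $U$ is convex in $y$, so $U-\lm(x-y)\le\mu$ there. The function $U+\lm(x-y)$ increases in $x$. At $x=a$ it is least for some $y\le0$, and dropping the term in $y^3$ shows that it is at least $\mu$. Thus $|U-\mu|\le\lm(x-y)$ on $\Delta$.

For $y\le-a$ we have $|x+y|/2\le\lm(x-y)$. Now apply (\ref{chi}) and the first inequality of (\ref{sums}).
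\end{proof}

\subsection{Estimates up to half flux}

\begin{lem}\label{form}
Let $h=\frac58x+\frac5{24}y+\frac{5y^2}{24x}-\frac{y^3}{24x^2}$. Then
$$F'=\int_\Delta h\,d\chi-\frac{\pi s}{12}\,\tau\big(P_1|H|^{-1}(4c+w)\big)+\mathcal E,\qquad |\mathcal E|\le0.748\,S^2a^{-5}.$$
Moreover,
$$|\mathcal E|\le\begin{cases}0.156\sqrt\de+245\de^2&(\de\le0.007),\\ 0.023+0.1\de&(0.007\le\de\le0.11).\end{cases}$$
\end{lem}

\begin{proof}
Subtract $\pi/2$ times (\ref{trap}), with $g(H)=-P_1|H|^{-1}/12$, from the formula (\ref{chi}) for $F'$. This gives the first two terms. It leaves $\mathcal E=\frac\pi2\iint\Theta\,d\Gamma$, taken over $|x|,|y|\ge a$, where
$$\frac{\Theta}{(|x|-|y|)^3}=\begin{cases}\dfrac1{24x^2y^2}&(xy>0),\\[8pt]
-\dfrac1{24x^2y^2}-\dfrac1{4|xy|(|x|+|y|)^2}&(xy<0).\end{cases}$$
Since $\frac5{48}\max_{r\ge1}\frac{r-1}{r^2(r+1)^2}<0.00372$, we have
$$|\Theta|\le0.00372\,(x^2-y^2)^2\min(|x|,|y|)^{-5}.$$
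Multiplying $\Gamma$ by $(x^2-y^2)^2$ replaces $D$ by $\Xi=[D,H^2]$. By (\ref{r4}), $\tau(\Xi^*\Xi)=128S^2$, which gives the first bound. For $\de\le0.11$, Proposition \ref{gap}(iii) bounds it by the convex function $0.001649(1+10.5\de)^{5/2}\de^{-1/2}$. This gives the last bound.

Let $\de\le0.007$. We have $\|\{D^*,D\}\|\le16$. The two translations in each term of $D'$ have anticommutator of norm $2|\cos3\te|\le0.132$. Hence $\|\{D'^*,D'\}\|\le32\cdot1.066$. The triangle inequality for the norm $\|\{X^*,X\}\|^{1/2}$ gives $\|\{\Xi^*,\Xi\}\|\le1060S^2$. So $|\mathcal E|\le6.2\,S^2\tau(P_1|H|^{-5})$, and Lemma \ref{maj} applies.
\end{proof}

\begin{pro}\label{up}
(i) Let $L=(16\pi\de-2\pi c^2+b^2)^{1/2}$. If $b\le0.42a$ and $L\le1.5a$, then
$$F'\le\tfrac58L+0.3b-S\big(\tfrac\pi6\al\sqrt{2\al}+0.046\big)+|\mathcal E| .$$

(ii) $F'\le\sqrt{\vp(\de)}$ for $\de\le0.11$, and $F'\ge1.25\sqrt\de$ for $\de\le0.08$.
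\end{pro}

\begin{proof}
If $b\le0.42a$, then $-\frac5{24}b\le h-\frac58x\le0.3b$ on $\Delta$. Put $\lm=5/(16L)$ and $\mu=\lm(L^2+b^2)+0.3b$. Then $h\le\mu+\lm(x^2-y^2)$, since $2Lx\le L^2+x^2$. Also $h\ge\mu-\lm(x^2-y^2)$, since
$$(L^2+2b^2-a^2)/(2L)+0.814\,b\le0.88\,a .$$
By (\ref{sums}), $\int_\Delta h\,d\chi\le\frac58L+0.3b$. Jensen's inequality gives $\tau(P_1|H|^{-1})\ge\al\sqrt{2\al}$. Proposition \ref{gap} gives $\tau(P_1|H|^{-1}w)\ge c/\sqrt8$. This proves (i).

For (ii) take $a^2=16\pi\de/(1+10.5\de)$ and $b=10\de^{3/2}$. Then $L^2\le16\pi\de-48.5\de^2$, and (i) yields
$$F'\le4.432\sqrt\de-1.93\de+0.87\de^{3/2}+5.7\de^2+|\mathcal E| .$$
Insert the last two bounds of Lemma \ref{form}. The right side is then below $\sqrt{21.3\de}$ for $\de\le0.01$, and its square is below $17.3\de+0.038$ on $[0.01,0.11]$.

If $\de\le0.08$, then $b\le0.16a$. With $\lm=0.15/a$ and $\mu=\frac58a-\frac5{24}b+\lm(a^2-b^2)$ we again have $|h-\mu|\le\lm(x^2-y^2)$. Here the upper bound reduces to a quadratic in $x/a$ with negative discriminant. Also $\tau(P_1(4c+w))\le(4\pi+8)\de$. Therefore
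$$F'\ge0.775a-12.93\,\de/a-\tfrac5{24}b-|\mathcal E| .$$
For $\de\le0.05$ use $a\ge5.74\sqrt\de$ and $|\mathcal E|\le0.31\sqrt\de$. For $0.05\le\de\le0.08$ use $a\ge5.22\sqrt\de$ and $|\mathcal E|\le0.13\sqrt\de$.
\end{proof}

\section{The optimal flux}

\subsection{Intermediate densities}

\begin{lem}\label{poly}
(i) $F(1/2)>0.958$, and
$$F(\al)\ge\begin{cases}1.572\al+0.00175(163.16-22.32C-48C^2)&(0.27\le\al\le0.32),\\
1.3708\al+0.0028(115-42.8C-48C^2)&(0.32\le\al\le0.39).\end{cases}$$
Both right sides are concave.

(ii) $K(\nu,\al)\le\nu+0.456$ for $\al\le0.19$, and $K(\nu,\al)\le0.75\nu+0.555$ for $0.19\le\al\le0.27$.
\end{lem}

\begin{proof}
At $\al=1/2$ we have $H^2=4+z$, whence $F(1/2)=\sum_n\binom{1/2}{2n}\binom{2n}n^216^{-n}$. The terms with $n\le4$ add up to more than $0.96027$. Each later term is at most $0.0319\,n^{-5/2}$ in modulus, and together they contribute less than $0.00223$.

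Suppose that $p\le0$ on $[0,b^2]$ and $p(X)\le\sqrt X-\mu$ on $[a^2,8]$. Then $F\ge\mu\al+\frac12\tau\,p(H^2)$. We use the gap bounds $a_j,b_j$ of the table below, which do not depend on this lemma. On the first interval $a=2.092$ and $b=0.975$, and we take
$$p=0.0035X(X-0.96)(14.25-X),\qquad\mu=1.572 .$$
On the second $a=1.705$ and $b=0.802$, and we take
$$p=0.0056X(X-0.65)(12-X),\qquad\mu=1.3708 .$$
The third derivative of $\sqrt X-p$ is positive. So it suffices to check $X=a^2$ and the one local minimum, which is near $6.75$ and $5.94$ respectively. Now use (\ref{mom}).

On $[0,16]$ we have $(\sqrt X-1)_+\le0.275X-0.00546X^2$. This gives $\tau(H-1)_+\le0.456$ for $\al\le0.1$. Next, $4\mu(x-\mu)_+\le x^2-(x-2\mu)_+^2$ for $x\ge0$. By Jensen's inequality and Proposition \ref{gauss}(i),
$$4\mu\,\tau(H-\mu)_+\le2-\al\big(\Lambda(\al)/\al-2\mu\big)^2 .$$
Take $\mu=1$ on $[0.1,0.19]$ and $\mu=0.75$ on $[0.19,0.27]$. The subtracted term is log-concave in $\al$, so only the endpoints need checking.
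\end{proof}

Put $\al_j=j/100$ and $I_j=[\al_{j-1},\al_j]$. The following table has three properties.
\begin{itemize}
\item On $I_j$, the numbers $a_j,b_j$ are gap bounds and $f_j^-\le F'\le f_j^+$.
\item On $I_j$ we have $F\le F_j^+$.
\item $F\ge F^-$ on $[0.15,0.5]$, where $F^-$ is the polygon through the points $(\al_j,F_j^-)$ and $(0.5,0.958)$.
\end{itemize}
The indices $n_j$ and $m_j$ are used in 7.2.

\begin{center}\small
\begin{tabular}{c|cc|cc|cc|cc}
$j$&$a_j$&$b_j$&$f_j^-$&$f_j^+$&$F_j^-$&$F_j^+$&$n_j$&$m_j$\\\hline
15&&&&&.4739&&&\\
16&3.107&1.860&2.321&2.65&.4976&.5003&19&18\\
17&3.057&1.783&2.235&2.61&.5204&.5231&20&19\\
18&3.005&1.712&2.148&2.57&.5424&.5453&21&20\\
19&2.953&1.647&2.062&2.54&.5636&.5667&22&21\\
20&2.900&1.587&1.976&2.52&.5840&.5876&23&22\\
21&2.846&1.533&1.891&2.49&.6036&.6078&24&23\\
22&2.790&1.485&1.804&2.48&.6225&.6274&25&24\\
23&2.731&1.442&1.715&2.46&.6406&.6465&26&25\\
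24&2.671&1.406&1.626&2.46&.6580&.6651&27&26\\
25&2.608&1.355&1.534&2.43&.6747&.6831&27&27\\
26&2.543&1.205&1.442&2.31&.6907&.7007&29&29\\
27&2.474&1.058&1.346&2.19&.7135&.7179&30&29\\
28&2.403&.975&1.248&2.14&.7300&.7347&31&30\\
29&2.330&.951&1.149&2.14&.7459&.7512&32&31\\
30&2.253&.922&1.047&2.02&.7611&.7674&33&32\\
31&2.174&.888&1.037&1.97&.7758&.7835&34&33\\
32&2.092&.848&.970&1.92&.7873&.7993&35&34\\
33&2.008&.802&.900&1.86&.8009&.8125&36&36\\
34&1.968&.751&.863&1.80&.8136&.8247&37&37\\
35&1.920&.694&.819&1.74&.8257&.8367&38&38\\
36&1.870&.633&.783&1.67&.8372&.8486&39&39\\
37&1.817&.568&.735&1.61&.8482&.8603&42&40\\
38&1.762&.500&.684&1.54&.8588&.8718&42&41\\
39&1.705&.431&.630&1.47&.8691&.8832&43&42\\
40&1.646&.364&.590&1.40&.8750&.8945&44&\\
41&1.584&.301&.534&1.40&.8803&.9056&44&\\
42&1.519&.244&.473&1.40&.8932&.9166&45&\\
43&&&.330&&.9047&&&\\
44&&&.306&&.9155&&&\\
45&&&.279&&.9255&&&
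\end{tabular}
\end{center}

The entries are obtained as follows.
\begin{enumerate}
\item For $j\le33$, $a_j$ is the decreasing function $a_G$ at $\al_j$. On $[0.33,1/3]$ we have $a_G>1.98$. On $I_j\cap[1/3,1/2]$ we use Proposition \ref{gap}(ii): $a_j^2$ is the smaller root of $X=R+QX^2$, with $R$ taken at the right end and $Q$ at the left end. This root is less than the minimum in that proposition.
\item For $j\le24$, $b_j$ is the decreasing function of Proposition \ref{weak}(ii) at $\al_{j-1}$. For $j\ge25$, $b_j$ solves (\ref{cen}) at $\al_{j-1}$. Differentiation shows that the left side of (\ref{cen}), with $b=b_j$, decreases in $\al$ on $I_j$.
\item $F_j^+$ is the smaller of $\sqrt{2\al}$ and $(\al^5(104+72C+24C^2))^{1/6}$ at $\al_j$. Both functions increase.
\item For $j\le30$, $f_j^-$ comes from (\ref{lip}). For $31\le j\le42$ it comes from Proposition \ref{low}, with $(\beta,\lm)=(1/38,0.15)$ up to $j=35$, $(1/33,0.16)$ up to $j=39$, and $(1/22,0.19)$ afterwards. In each case the maximum of $U-\lm(x-y)$ is at a corner $(\sqrt8,\pm b)$. For $j\ge43$ we use Proposition \ref{up}(ii).
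\item For $j\le29$, $f_j^+$ comes from (\ref{lip}). For $30\le j\le39$ it comes from Proposition \ref{up}(i) and the first bound for $\mathcal E$, with each monotone factor taken at its unfavourable end. For $j\ge40$ we use Proposition \ref{up}(ii).
\item The bound $F^-$ comes from the concave function $\Lambda$ on $[0.15,0.26]$, and from Lemma \ref{poly} on $[0.27,0.39]$. On $I_{27}$ we integrate $f_{27}^+$ backwards from $0.27$. On $[0.39,0.41]$ we integrate $f_{40}^-$ and $f_{41}^-$. On $[0.41,0.5]$ we use the concave bound $0.958-\int_0^\de\sqrt\vp$.
\end{enumerate}

\subsection{Proof of optimality}

\begin{thm}\label{main}
Let $0<\nu<1$ and $\al\in\mathbb R$. Then $K(\nu,\al)\le K(\nu,\nu)$, with equality if and only if $\al\equiv\pm\nu\pmod1$.
\end{thm}

\begin{proof}
By 2.1 we may assume $0\le\al\le1/2$, $0<\nu\le1/2$ and $\al\ne\nu$. We show that $K(\nu,\al)<F(\nu)$.

\medskip\noindent\emph{Case 1: $\al<\nu$ and $\al\le0.15$.}
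Let $\nu\le1.25\al$. For $u\le0.19$ we have $a_G(u)\ge4-2\pi u$ and $F(u)\le4u$, so $F'(u)\ge4-4\pi u$ by (\ref{lip}). The mean of $F'$ on $[\al,\nu]$ is therefore at least $4-9\ga$. This exceeds $b=4-9.1\ga$, and (\ref{lin}) applies.

For $1.25\al\le\nu\le0.3$ we have $K(\nu,\al)\le\Lambda(\nu)<F(\nu)$. For $\nu\ge0.3$ we have $K(\nu,\al)\le\nu+0.456<F^-(\nu)$.

\medskip\noindent\emph{Case 2: $\al<\nu$ and $\al\in I_j$, $16\le j\le42$.}
Since $f_j^->b_j$, the function $F(u)-b_ju$ increases strictly on $I_j$. By (\ref{lin}) this settles $\nu\le\al_j$. For larger $\nu$ it suffices to show
\begin{equation}\label{row}
F(\nu)>F(\al_j)+b_j(\nu-\al_j).
\end{equation}
The table shows that $\sum_{i=j+1}^n(f_i^--b_j)>0$ for $j<n\le n_j$. This gives (\ref{row}) for $\nu\le\al_{n_j}$.

Comparing at the vertices, we see that $F_j^++b_j(\nu-\al_j)<F^-(\nu)$ for $\al_{n_j}\le\nu\le\nu_j$, where
$$\nu_j=0.3\quad(j\le19),\qquad\nu_j=0.34\quad(20\le j\le27),\qquad\nu_j=0.5\quad(j\ge28).$$
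For $j\le27$ and $\nu\ge\nu_j$, the corresponding line of Lemma \ref{poly}(ii) lies below $F^-$.

\medskip\noindent\emph{Case 3: $0.42\le\al<\nu$.}
By Proposition \ref{up}(ii), the mean of $F'$ on $[\al,\nu]$ is at least $\frac56\sqrt\de$. This exceeds $b=10\de^{3/2}$.

\medskip\noindent\emph{Case 4: $\nu<\al$ and $\nu\le0.15$.}
Let $\al\le1.25\nu$. For $u\in[\nu,\al]$ with $u\le0.15$, Proposition \ref{weak}(ii) and (\ref{lip}) give
$$F'(u)\le4-2.55\pi\nu<4-2\pi\al\le a_G(\al).$$
For $0.15\le u\le\al$ we have $F'(u)\le2.65<a_G(\al)$. So (\ref{lin}) applies.

Let $\al\ge1.25\nu$ and put $x=\pi\nu$. Then $1+\tan(1.25x)>1+x+0.6x^2\ge e^{x+x^2/400}$. By (\ref{norm}), $K(\nu,\al)\le\nu\|H\|\le\Lambda(\nu)<F(\nu)$.

\medskip\noindent\emph{Case 5: $\nu<\al$ and $\nu\in I_j$, $16\le j\le39$.}
Write $m=m_j$. The columns $f^+$ and $a$ are nonincreasing, and $f_j^+<a_m$. So (\ref{lin}) settles $\al\le\al_m$. Let $\al\ge\al_m$.

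For $j\le31$ use the second bound of (\ref{hol}). It decreases in $\al$, so we may take $\al=\al_m$. The resulting bound for $K$ is concave in $\nu$, and its tangent at $\nu=\al_m$ lies below $F^-$ at both ends of $I_j$.

For $j\ge32$ we have $F^-(\nu)^2>1.935\nu$. By the first bound of (\ref{hol}) it suffices to show $\int_\nu^\al E_\al^2\ge0.065$. If $\al\in I_i$ with $m<i\le42$, the integral is at least $(\al_{i-1}-\al_j)a_i^2>0.069$. If $0.06\le\de\le0.08$, it is at least
$$(0.11-\de)\frac{16\pi\de}{1+10.5\de}>0.065 .$$
If $\de\le0.06$, it is at least $\int_{0.06}^{0.11}\vp>0.075$, by Lemma \ref{maj}.

\medskip\noindent\emph{Case 6: $0.39\le\nu<\al$.}
Put $\si=\frac12-\nu$. By Proposition \ref{up}(ii) and Lemma \ref{maj},
$$F(\al)-F(\nu)\le\int_\de^\si\sqrt\vp<\int_\de^\si\bar E=F(\al)-K(\nu,\al).$$
This completes the proof.
\end{proof}

Theorem \ref{main} compares uniform fields only. A further problem is whether flux $2\pi\nu$ remains optimal at every density when the flux may vary from plaquette to plaquette, as it does at the densities treated in \cite{L} and \cite{Z}. Both the chiral representation and the relations of 2.2 use the uniformity of the field, so our argument does not decide this.

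\begin{thebibliography}{HLRW}
\bibitem[BJK]{BJK} S.~Becker, S.~Jitomirskaya and I.~Krasovsky, Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum, arXiv:1909.04429.
\bibitem[Be]{Be} J.~Bellissard, Lipschitz continuity of gap boundaries for Hofstadter-like spectra, Comm. Math. Phys. 160 (1994), 599--613.
\bibitem[Bo]{Bo} F.~P.~Boca, Projections in rotation algebras and theta functions, Comm. Math. Phys. 202 (1999), 325--357.
\bibitem[HHK]{HHK} X.~Han, S.~A.~Hartnoll and J.~Kruthoff, Bootstrapping matrix quantum mechanics, Phys. Rev. Lett. 125 (2020), 041601.
\bibitem[HS]{HS} E.~M.~Harrell and J.~Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, Trans. Amer. Math. Soc. 349 (1997), 1797--1809.
\bibitem[HLRW]{HLRW} Y.~Hasegawa, P.~Lederer, T.~M.~Rice and P.~B.~Wiegmann, Theory of electronic diamagnetism in two-dimensional lattices, Phys. Rev. Lett. 63 (1989), 907--910.
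\bibitem[L]{L} E.~H.~Lieb, Flux phase of the half-filled band, Phys. Rev. Lett. 73 (1994), 2158--2161.
\bibitem[N]{N} T.~Nakashima, Irreducible modules of finite dimensional quantum algebras of type A at roots of unity, J. Math. Phys. 43 (2002), 2000--2014.
\bibitem[RB]{RB} R.~Rammal and J.~Bellissard, Ground state of the Fermi gas on 2D lattices with a magnetic field, J. Phys. France 51 (1990), 2153--2165.
\bibitem[ST]{ST} H.~Schulz-Baldes and S.~Teufel, Orbital polarization and magnetization for independent particles in disordered media, Comm. Math. Phys. 319 (2013), 649--681.
\bibitem[WZ]{WZ} P.~B.~Wiegmann and A.~V.~Zabrodin, Algebraization of difference eigenvalue equations related to $U_q(sl_2)$, Nucl. Phys. B 451 (1995), 699--724.
\bibitem[Z]{Z} Q.~Zhang, Lieb's optimal flux problem at quarter filling on the square lattice, arXiv:2612.30156.
\end{thebibliography}
\end{document}
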